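\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\outdeg}{\operatorname{outdeg}}
\newcommand{\ceil}[1]{\left\lceil #1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}

\title{Distributed Forest Partitions With One Extra Forest\\ in Optimal Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The edges of a graph of arboricity $\Gamma$ can be partitioned into $\Gamma$ forests, but a distributed algorithm may need linearly many rounds to do so. Previous algorithms with polylogarithmically many rounds used either at least $2\Gamma$ forests or a number of extra forests that grows with the maximum degree or with $n$. Harris, Su and Vu left open whether a constant excess can be achieved efficiently.

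We give a deterministic LOCAL algorithm that computes $\ceil{(1+\epsilon)\Gamma}$ forests in $\O(\epsilon^{-1}\log n)$ rounds for every $0<\epsilon\le 1$. In particular, it computes $\Gamma+1$ forests in $\O(\Gamma\log n)$ rounds. It also handles multigraphs and color lists. We prove a matching lower bound that holds for randomized algorithms on simple graphs.

We also adapt the pseudoforest-to-forest conversion of Blumenstock and Fischer to small messages. This gives a randomized CONGEST algorithm that partitions a simple graph into $\Gamma+2$ forests in $\poly(\Gamma,\log n)$ rounds.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a loopless graph with $n$ vertices, and let $e(X)$ be the number of edges with both ends in $X\subseteq V$. A \emph{forest partition} colors the edges so that no cycle is monochromatic. The least number of colors that suffices is the \emph{arboricity}, which Nash-Williams \cite{NW} showed to be
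\begin{align}\label{eq:nw}
\Gamma(G)=\max_{|X|\ge 2}\ceil{\frac{e(X)}{|X|-1}}.
\end{align}
If one cycle is tolerated in every monochromatic component, the color classes are \emph{pseudoforests}. The least number of colors is then the \emph{pseudoarboricity} \cite{PQ}
\begin{align*}
p(G)=\ceil{d^*(G)},\quad\text{where}\quad d^*(G)=\max_{X\neq\emptyset}\frac{e(X)}{|X|}.
\end{align*}
We always have $d^*\le p\le\Gamma$, and without parallel edges the last gap is small.
\begin{theorem}[\cite{PQ}]\label{thm:pq}
Every simple graph satisfies $\Gamma\le p+1$.
\end{theorem}

Now suppose that $G$ is a communication network whose vertices have to find a forest partition. Barenboim and Elkin \cite{BE10} obtain $(2+\epsilon)\Gamma$ forests in $\O(\epsilon^{-1}\log n)$ rounds, and their algorithm has become a standard tool for sparse networks. They asked for an efficient algorithm with fewer than $2\Gamma$ forests \cite[Open Problem 11.10]{BE13}. Ghaffari and Su \cite{GS} and Harris, Su and Vu \cite{HSV} obtain $(1+\epsilon)\Gamma$ forests. However, for $\poly(\epsilon^{-1},\log n)$ rounds they need the excess $\epsilon\Gamma$ to grow with $n$ or with the maximum degree $\Delta$. The smallest excess known was three, at a cost of $\O(\Delta^2\Gamma\log^4 n\log\Delta)$ rounds \cite{HSV}. When introducing the version with color lists, Harris, Su and Vu single out an efficient algorithm for constant excess as a key open problem. No such algorithm was known without lists either.

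We solve this problem, with and without lists. The excess can be one, the algorithm is deterministic, and the number of rounds is optimal up to a constant factor. Excess zero requires $\Omega(n)$ rounds in general \cite{HSV}.

Our LOCAL algorithm resembles, and our CONGEST algorithm adapts, the sequential approximation scheme of Blumenstock and Fischer \cite{BF}. They do all the optimization on pseudoforests, where augmenting paths of logarithmic length suffice, and remove the cycles afterwards. To this end they collect one edge of each cycle in a \emph{surplus graph}, whose components they keep small by swapping colors. The obstacle in a network is that a monochromatic cycle may be too long for any vertex to see. We give two ways around it. With large messages, we construct pseudoforests whose cycles all lie in clusters of small diameter, and then convert each cluster separately. With small messages, we build the surplus graph for the short cycles only. Its components are so small that it can also take up random edges from all long paths, which destroys the long cycles without detecting them.

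\section{Paper Outline and Contributions}
Earlier work is reviewed in Section \ref{sec:related}, and Section \ref{sec:notation} defines the models. In Sections \ref{sec:warmup} and \ref{sec:clusters} we prove the main theorem.

\begin{theorem}\label{thm:local}
Let $G$ be a loopless multigraph whose vertices know a positive real $d\ge d^*$ and an integer $k>d$. There is a deterministic LOCAL algorithm with
\[
\O\Bigl(1+\frac{\log n}{\log(k/d)}\Bigr)
\]
rounds that computes an orientation with outdegrees at most $k$. If $k\ge\Gamma$ and every edge has a list of at least $k$ colors, it also computes a rooted forest partition in which every edge has a color from its list.
\end{theorem}

Taking all lists equal to $\{1,\dots,k\}$ gives the following special cases, where $0<\epsilon\le1$. As usual in this area, the vertices are given the parameters involved.
\begin{itemize}
\item With $d=\Gamma$, we obtain $\ceil{(1+\epsilon)\Gamma}$ forests in $\O(\epsilon^{-1}\log n)$ rounds, and thus $\Gamma+1$ forests in $\O(\Gamma\log n)$ rounds. Any known upper bound may take the place of $\Gamma$.
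\item By Theorem \ref{thm:pq}, a simple graph can be partitioned into $p+1$ forests in $\O(p\log n)$ rounds.
\item Slack is needed only with respect to $d^*$. If $\Gamma\ge(1+\epsilon)d^*$, we obtain exactly $\Gamma$ forests in $\O(\epsilon^{-1}\log n)$ rounds.
\end{itemize}

In Sections \ref{sec:surplus} to \ref{sec:long}, we convert $k$ pseudoforests into $k+1$ forests with messages of $\O(\log n)$ bits. This leads to our second algorithm.

\begin{theorem}\label{thm:congest}
Let $G$ be a simple graph whose vertices know $d\ge\max(1,d^*)$ and $0<\epsilon\le1$. With high probability, a rooted partition into $\ceil{(1+\epsilon)d}+1$ forests of depth $\O(\epsilon^{-4}\log n)$ can be computed in $\poly(\epsilon^{-1},\log n)$ CONGEST rounds. In particular, $p+2\le\Gamma+2$ forests can be computed in $\poly(p,\log n)$ rounds.
\end{theorem}

Finally, Section \ref{sec:lower} shows that the round complexity in Theorem \ref{thm:local} is tight, both in $n$ and in the slack.

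\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all integers $2\le a<k\le n^c$. A LOCAL algorithm that partitions every simple $n$-vertex graph of arboricity at most $a$ into $k$ forests with probability at least $1/2$ needs at least
$c\log n/\log(k/a)-1$
rounds. This is true even if the forests need not be rooted.
\end{theorem}

\section{Related Work}\label{sec:related}
Table \ref{tab:rounds} in Appendix \ref{sec:table} compares the algorithms for forest partitions.

\paragraph*{Forests.}
The algorithm of Barenboim and Elkin \cite{BE10} repeatedly removes all vertices of small degree and orients their edges outwards. It produces an acyclic orientation, which is the reason for the factor two. Ghaffari and Su \cite{GS} use random star forests and need excess $\Omega(\sqrt{\Gamma\log n})$. Harris, Su and Vu \cite{HSV} combine network decompositions with local augmenting sequences. They need $\epsilon^{-1}\poly(\log n)$ rounds if the excess is $\Omega(\log\Delta/\log\log\Delta)$, or $\Omega(\sqrt{\log\Delta}+\log\Gamma)$ in simple graphs. Their list algorithms require a larger excess. These algorithms are randomized and can be derandomized at a polylogarithmic cost \cite{RG}. Most algorithms in \cite{HSV} also bound the diameter of the trees. Theorem \ref{thm:local} does not, but the diameter reduction of \cite{HSV} can be applied to its output at the price of $\ceil{\epsilon\Gamma}$ further forests.

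The known lower bounds are $\Omega(\log n/\log\Gamma-\log^*n)$ rounds for $\O(\Gamma)$ forests \cite{BE10}, and $\Omega(\epsilon^{-1})$ rounds for $(1+\epsilon)\Gamma$ forests in multigraphs \cite{HSV}.

\paragraph*{Pseudoforests.}
An orientation with outdegrees at most $k$ yields $k$ pseudoforests. Brodal and Fagerberg \cite{BrF} and Kowalik \cite{Ko} showed that slack in $k$ guarantees short augmenting paths, and Lemma \ref{lem:growth} is their counting argument. Distributed $(1+\epsilon)$-approximations of the smallest maximum outdegree were given in \cite{GS,Ha,SV,HSV}, among others. The best bounds were $\O(\epsilon^{-1}\log^3n)$ rounds with randomization \cite{HSV}, and $\tilde\O(\epsilon^{-2}\log^2n)$ rounds deterministically if the excess is at least $32$ \cite{SV}. The latter holds in CONGEST. In the LOCAL model, Theorem \ref{thm:local} improves on both.

\paragraph*{Techniques.}
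Brandt, Maus, Narayanan, Schager and Uitto \cite{Hall} compute sinkless orientations of hypergraphs by letting every vertex choose a local solution and overlaying these solutions in a fixed order. We use their overlay principle in Lemma \ref{lem:clusters}. The surplus graph, its color swaps and the grouping of pseudoforests into tuples are due to Blumenstock and Fischer \cite{BF}, and Lemmas \ref{lem:duplicate} and \ref{lem:cycle} adapt their arguments to cycles of bounded length. Christiansen and Rotenberg \cite{CR} convert pseudoforests into $\Gamma+2$ forests in dynamic graphs. Random star centers go back to Alon, McDiarmid and Reed \cite{AMR}, and long monochromatic paths are cut at random in \cite{HSV}, where the cut edges receive additional colors.

\section{Notation and Preliminaries}\label{sec:notation}
Graphs are finite and loopless, and may have parallel edges unless they are called simple. The set of vertices at distance at most $r$ from $v$ is $B(v,r)$. In a \emph{$k$-orientation}, every vertex is the tail of at most $k$ edges.

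In the LOCAL model, the vertices know $n$ and have distinct identifiers of $\O(\log n)$ bits. They work in synchronous rounds, in each of which they may send a message to every neighbor. In the CONGEST model, a message has $\O(\log n)$ bits. Randomized algorithms use private random bits. \emph{With high probability} (w.h.p.) means with probability at least $1-n^{-c}$ for a constant $c$ of our choice. Each vertex has to output the colors and, where applicable, the directions of its edges.

An orientation together with an edge coloring is called \emph{functional} if no vertex is the tail of two edges of the same color. A $k$-orientation becomes functional with $k$ colors when every vertex numbers its outgoing edges. In a functional coloring, a monochromatic subgraph has at most as many edges as vertices. Hence every monochromatic component contains at most one cycle, and this cycle is directed. Reversing the cycle keeps the coloring functional. A \emph{rooted forest partition} is a functional coloring without monochromatic cycles.

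\begin{lemma}\label{lem:growth}
Let $k>d\ge d^*$ with $d>0$, and put $R=\floor{\log n/\log(k/d)}+1$. Let some edges of $G$ be oriented. There are no nonempty sets $X_0\subseteq\dots\subseteq X_R$ such that, for all $r<R$, every vertex of $X_r$ has at least $k$ outgoing edges that end in $X_{r+1}$.
\end{lemma}
\begin{proof}
Such sets would satisfy $k|X_r|\le e(X_{r+1})\le d|X_{r+1}|$, and hence $|X_R|\ge(k/d)^R>n$.
\end{proof}

We use three further results from the literature.

\begin{theorem}[Seymour \cite{Se}]\label{thm:seymour}
If a multigraph has arboricity at most $k$ and each edge has a list of at least $k$ colors, then it has a forest partition in which each edge has a color from its list.
\end{theorem}

A \emph{layered network} of depth $h$ has layers $V_0,\dots,V_h$ and arcs only from one layer to the next. A flow from $V_0$ to $V_h$ is \emph{blocking} if it saturates an arc of every directed path from $V_0$ to $V_h$.

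\begin{theorem}[Haeupler, Hershkowitz and Saranurak {\cite[Lemma 7.2]{HHS}}]\label{thm:blocking}
In a layered network of depth $h$ with polynomially bounded integer capacities, an integral blocking flow can be computed w.h.p.\ in $\poly(h,\log n)$ CONGEST rounds.
\end{theorem}

\begin{theorem}[Erd\H{o}s and Sachs \cite{ES}]\label{thm:es}
For all integers $D,g\ge3$, there is a simple $D$-regular graph with girth at least $g$ and at most $D^g$ vertices.
\end{theorem}

\section{Warm-Up: Orienting Around One Vertex}\label{sec:warmup}
In this section and the next, $k$, $d$ and $R$ are as in Lemma \ref{lem:growth}. Call $Y\subseteq V$ \emph{removable} if the edges with at least one end in $Y$ can be oriented so that all tails lie in $Y$ and all outdegrees are at most $k$. Such a set takes care of its entire boundary. A single vertex is removable exactly if its degree is at most $k$, and for $k<2d^*$ there may be no such vertex. However, removable sets of small radius exist everywhere.

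\begin{lemma}\label{lem:removable}
Every vertex $v$ lies in a removable set $Y_v\subseteq B(v,R)$.
\end{lemma}
\begin{proof}
Let $B=B(v,R)$. Among all orientations of the edges incident with $B$ that have all tails in $B$, choose one that minimizes
\[
\sum_{u\in B}\max(0,\outdeg(u)-k).
\]
Let $X$ be the set of vertices that can be reached from a vertex of outdegree greater than $k$ by a directed path in $G[B]$, possibly of length zero. Every vertex of $X$ has outdegree at least $k$, since otherwise reversing such a path would decrease the sum.

No edge is directed from $X$ to $B\setminus X$. Thus every edge incident with $Y_v:=B\setminus X$ has its tail in $Y_v$. The outdegrees in $Y_v$ are at most $k$, so $Y_v$ is removable.

Suppose that $v\in X$, and put $X_r=X\cap B(v,r)$. For $r<R$, an edge with its tail in $X_r$ ends in $B(v,r+1)\subseteq B$, and therefore in $X_{r+1}$. This contradicts Lemma \ref{lem:growth}.
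\end{proof}

\section{Converting Cluster by Cluster}\label{sec:clusters}
The sets $Y_v$ overlap, and their orientations may disagree. We settle every disagreement in favor of the smaller identifier. Besides producing a $k$-orientation, this confines all directed cycles to small regions. Below, vertices are compared by their identifiers.

\begin{lemma}\label{lem:clusters}
In $\O(R)$ LOCAL rounds, one can deterministically compute a $k$-orientation and a leader $\ell(x)\in B(x,R)$ for each vertex $x$ such that $\ell(x)\le\ell(y)$ for every edge $x\to y$.
\end{lemma}
\begin{proof}
Every vertex $v$ learns the edges incident with $B(v,R)$. It computes a set $Y_v$ as in Lemma \ref{lem:removable} and an orientation $O_v$ that certifies its removability, and sends both to $B(v,R)$. Let $\ell(x)$ be the smallest $v$ with $x\in Y_v$, which exists because $x\in Y_x$. An edge $xy$ with $\ell(x)\le\ell(y)$ is oriented as in $O_{\ell(x)}$.

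If $\ell(x)<\ell(y)$, then $y\notin Y_{\ell(x)}$, so the edge is directed from $x$ to $y$. Hence leaders never decrease along an edge. It follows that every edge with tail $x$ is oriented according to $O_{\ell(x)}$, and there are at most $k$ such edges.
\end{proof}

A \emph{cluster} is a maximal set of vertices with the same leader. In the $k$ pseudoforests given by this orientation, every cycle lies inside a cluster. Recoloring a cluster carelessly could create a cycle that passes through several clusters. To prevent this, we treat everything outside the cluster as a single root.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Lemma \ref{lem:clusters} provides the orientation. Now let $k\ge\Gamma$. For a cluster $C$, let $G_C$ be the multigraph on $C\cup\{*\}$ that consists of the edges with their tails in $C$, where every head outside $C$ is replaced by the new vertex $*$. Every edge of $G$ belongs to exactly one $G_C$.

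We claim that $\Gamma(G_C)\le k$. Let $X$ be a nonempty set of vertices of $G_C$. If $*\notin X$, then $X$ spans at most $k(|X|-1)$ edges because $k\ge\Gamma(G)$. If $*\in X$, then each edge spanned by $X$ has its tail in $X\setminus\{*\}$, so again there are at most $k(|X|-1)$ edges. The claim follows from \eqref{eq:nw}.

The leader of $C$ collects $G_C$ and its lists in $\O(R)$ rounds, and colors $G_C$ by Theorem \ref{thm:seymour}. In each color, it roots the tree containing $*$ at $*$ and the other trees arbitrarily. It directs all edges towards the roots and sends the result back.

Edges between different clusters keep their direction. Hence all edges with tail $x\in C$ still belong to $G_C$, and the coloring of $G$ is functional. A monochromatic cycle in $G$ would therefore be directed. Since leaders never decrease along an edge, it would lie in one cluster $C$. It would then be a monochromatic cycle of $G_C$, which does not exist.
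\end{proof}

\section{A Surplus Graph for Short Cycles}\label{sec:surplus}
With small messages, a leader can no longer collect its cluster. In this section and the next two, $G$ is simple and we start from an arbitrary functional coloring with colors $1,\dots,k$, where $k\le n$. For a sufficiently large constant $c_0$, let
\[
L=16(k+1)^4\ceil{c_0\ln n}.
\]
A monochromatic cycle is \emph{short} if it has at most $L$ edges, and \emph{long} otherwise.

A \emph{state} is a functional $k$-coloring together with a set $M$ of \emph{marked} edges such that every marked edge lies on a short cycle and no short cycle has two marked edges. Marked edges keep their colors. The \emph{surplus graph} is $H=(V,M)$. Cycles of the same color are vertex-disjoint, so two marked edges with a common end have different colors.

A short cycle without a mark is \emph{pending}. A component of $H$ is \emph{colorful} if its edges have distinct colors. The state is \emph{good} if every component of $H$ is a colorful tree, and hence has at most $k+1$ vertices. The initial state, in which $M=\emptyset$, is good. Our aim is a good state without pending cycles. We use two operations.
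\begin{description}
\item[Swap.] Let $vu$ and $vw$ be distinct marked edges. Reverse their cycles where necessary so that both edges have tail $v$, and exchange the colors of the two edges. Unmark each of them that does not lie on a short cycle afterwards.
\item[Slide.] Move the mark of a short cycle to an adjacent edge of the same cycle.
\end{description}

\begin{lemma}\label{lem:operations}
Both operations turn a state into a state with the same pending cycles. In each of the two colors of a swap, the monochromatic component of $v$ either keeps its vertex set, or is attached to another component by a bridge and loses its mark.
\end{lemma}
\begin{proof}
This is clear for a slide. A swap keeps the coloring functional because the two edges have the same tail. Let $i$ be the old color of $vu$. Removing $vu$ from color $i$ turns the component of $v$ into a tree without marked edges. Now $vw$ receives color $i$. If $w$ lies in this tree, exactly one cycle is closed, and it keeps the mark on $vw$ if and only if it is short. Otherwise $vw$ is a bridge in color $i$ and is unmarked. No other cycle of color $i$ is affected. The second color is symmetric.
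\end{proof}

\begin{lemma}\label{lem:duplicate}
If a component of $H$ is not colorful, then some sequence of swaps within it unmarks an edge.
\end{lemma}
\begin{proof}
Choose distinct marked edges $e_1,\dots,e_l$ with $l\ge2$ such that consecutive edges share a vertex and $e_1,e_l$ have the same color $i$. Swap $e_1$ with $e_2$, then $e_2$ with $e_3$, and so on, stopping as soon as an edge is unmarked. If this did not happen in the first $l-2$ swaps, then $e_{l-1}$ and $e_l$ would be adjacent marked edges of color $i$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $C$ be a colorful component of $H$, and let $uv$ be an edge on a cycle of $C$. Some sequence of swaps within $C$ either unmarks an edge or allows us to slide the mark from $uv$ to an edge $vw$ with $w\notin V(C)$.
\end{lemma}
\begin{proof}
The component $C$ has at least $|V(C)|$ edges, all of different colors. As $G$ is simple, fewer than $|V(C)|$ edges join $v$ to $V(C)$. Hence some color $i$ occurs in $C$ but on no unmarked edge between $v$ and $V(C)$. Transport $i$ to $uv$ by swaps as in the previous proof, and suppose that no edge is unmarked on the way. The short cycle through $uv$ now has color $i$. Its other edge $vw$ at $v$ is unmarked and has not been recolored. By the choice of $i$, we have $w\notin V(C)$.
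\end{proof}

Let $Z$ be a pending cycle in a good state. The \emph{repair} of $Z$ is the following procedure. All choices in it are made by a fixed rule based on the identifiers.
\begin{enumerate}
\item Let $x$ be the smallest vertex of $Z$ and $y$ its successor on $Z$. Let $X_0$ consist of the vertices in the $H$-components of $x$ and $y$. Mark $xy$ and set $X=X_0$.
\item If a component of $H[X]$ is not colorful, apply Lemma \ref{lem:duplicate}. Otherwise, if $H[X]$ has a cycle, apply Lemma \ref{lem:cycle}. If this leads to a slide to $vw$, perform it and add the $H$-component of $w$ to $X$. Repeat this step until neither case applies.
\end{enumerate}

\begin{lemma}\label{lem:repair}
The repair ends in a good state whose pending cycles are the old ones except $Z$. It performs at most one slide, and the final set $X$ is a union of at most three components of the initial surplus graph. Every edge whose color or mark changes has both ends in $X$.
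\end{lemma}
\begin{proof}
After the first step, $H$ has at most one cycle. Swaps add no edge to $H$. A slide deletes an edge of the cycle and adds an edge between two components, after which $H$ is a forest. Hence there is at most one slide. Every other iteration decreases $|M|$, so the procedure terminates. After each iteration, $X$ is a union of components of $H$, and the components outside $X$ are untouched. The remaining claims follow from Lemma \ref{lem:operations} and the stopping condition.
\end{proof}

\section{Repairing Many Cycles at Once}\label{sec:parallel}
To run repairs concurrently, we show that a repair reads few vertices and that a vertex is written by few repairs. Neither bound depends on $\Delta$.

Fix a good state. The \emph{record} of a vertex lists its outgoing edges and its incident marked edges, with their colors and marks. The \emph{trace} $T(v)$ is the set of vertices reachable from $v$ by a monochromatic directed path with at most $L$ edges. We have $|T(v)|\le kL+1$. Put
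\[
b=(k+1)(kL+1).
\]
Consider the repair of a pending cycle $Z$, with final set $X$. Its \emph{input set} is $I(Z)=\bigcup_{v\in X}T(v)$, where the traces refer to the state before the repair. By Lemma \ref{lem:repair}, $|I(Z)|\le 3b$. Its \emph{write set} $W(Z)$ consists of $X$ and the vertices of all short cycles that, at some time during the repair, have a marked edge with an end in $X$. The graph $G[W(Z)]$ is connected. Since only such cycles are reversed, the repair changes no record outside $W(Z)$.

\begin{lemma}\label{lem:read}
We have $W(Z)\subseteq I(Z)$. In every good state with the same records on $I(Z)$, the cycle $Z$ is pending and its repair performs the same operations.
\end{lemma}
\begin{proof}
Let $S$ be a short cycle that exists at some time during the repair and meets $X$. Cut $S$ into segments at its vertices in $X$. A segment with inner vertices has no edge with both ends in $X$, so none of its edges has been recolored. It was therefore monochromatic before the repair, and no inner vertex was the tail of both its edges on the segment. Thus the segment consisted of two directed paths, one possibly empty, that started at its ends. This shows $V(S)\subseteq I(Z)$, and in particular $W(Z)\subseteq I(Z)$.

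The records on $I(Z)$ determine the $H$-components that make up $X$, the traces of their vertices, and all colors, directions and marks in $G[I(Z)]$. Each step of the repair depends only on $G[X]$ and on the short cycles that meet $X$. As long as the two runs have agreed, the first paragraph applies to both and places these cycles in $G[I(Z)]$. By induction, the runs agree throughout.
\end{proof}

\begin{lemma}\label{lem:write}
Every vertex lies in $W(Z)$ for at most $kb^3$ pending cycles $Z$.
\end{lemma}
\begin{proof}
The following sets refer to the state before the repair. Let $U(v)$ consist of $v$ and the vertices of all monochromatic components that have a short cycle through $v$. A vertex lies in $k$ monochromatic components, each with at most one cycle, so it lies in $U(v)$ for at most $kL+1$ vertices $v$. Let $N(v)$ be the union of $U(v')$ over all $v'$ in the $H$-component of $v$. Then $v\in N(v)$, and a vertex lies in $N(v)$ for at most $b$ vertices $v$. We extend $U$ and $N$ to sets by taking unions.

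Consider an initial part of the repair of $Z$, and a fixed set $X'$ that contains the ends of all edges swapped in this part and of any edge from which a mark is slid. We claim that, throughout this part, every monochromatic component that has a marked edge with an end in $X'$ is contained in $U(X')$. After the first step this holds by the definition of $U$. A slide keeps the mark in its component. In a swap, the two components of the common vertex lie in $U(X')$. By Lemma \ref{lem:operations}, each of them either keeps its vertex set or loses its mark and joins another component. If the joined component has a marked edge with an end in $X'$, then that edge comes from the other component, which therefore also lies in $U(X')$. This proves the claim.

The vertex $y$ lies on $Z$, so $y\in N(x)$. If there is a slide to $vw$, then the claim for the part before the slide, with $X'=X_0$, gives $w\in U(X_0)=N(x)\cup N(y)$. The claim for the whole repair, with $X'=X$, gives
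\[
W(Z)\subseteq U(X)=N(x)\cup N(y)\cup N(w)\subseteq N(N(N(x))),
\]
where $N(w)$ is omitted if there is no slide. A given vertex lies in the last set for at most $b^3$ vertices $x$, and each $x$ lies on at most $k$ pending cycles.
\end{proof}

\begin{lemma}\label{lem:short}
A good state without pending cycles can be reached w.h.p.\ in $\poly(k,\log n)$ CONGEST rounds.
\end{lemma}
\begin{proof}
We proceed in phases. In a phase, the repair of every pending cycle is first simulated on the current state. Each pending cycle then becomes \emph{active} independently with probability $\pi=1/(6kb^4)$. The repair of $Z$ is executed if $Z$ is active and $W(Z')\cap I(Z)=\emptyset$ for all other active cycles $Z'$.

No executed repair changes a record in the input set of another. By Lemma \ref{lem:read}, executing them simultaneously has the same effect as executing them one after the other. By Lemma \ref{lem:repair}, the state stays good and no new pending cycle arises. By Lemma \ref{lem:write}, at most $3b\cdot kb^3$ write sets meet $I(Z)$. Hence $Z$ is repaired with probability at least $\pi/2$. There are at most $n^2$ pending cycles, so w.h.p.\ none remains after $\O(kb^4\log n)$ phases.

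It remains to implement a phase in $\poly(k,L)$ rounds.

\emph{Reading.} In step $j=1,\dots,L$, every vertex sends back along each incoming edge of color $i$ the record of its $(j-1)$-th successor in color $i$, if there is one. An edge carries one record, that is, $\O(k)$ messages, per step. Afterwards each vertex knows the records on its trace, and thus the pending cycles through it. Each component of $H$ pools this information into a \emph{file} of $\O(kb)$ messages, and each vertex sends the file of its component to all its neighbors.

\emph{Simulating.} The smallest vertex $x$ of $Z$ now has the files for $X_0$, which by the proof of Lemma \ref{lem:read} suffice to simulate the repair up to the slide. If there is a slide to $vw$, then $v\in X_0$ holds the file of $w$, and $x$ fetches it along a path in $G[X_0]$. This path has $\O(k)$ edges and lies in $W(Z)$, so each edge serves at most $kb^3$ such requests.

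\emph{Writing.} If $Z$ is active, $x$ registers it with all vertices of $W(Z)$ along a spanning tree of $G[W(Z)]$. This tree is known to $x$ and has at most $3b$ vertices, and each edge belongs to at most $kb^3$ such trees. We repeat the reading and fetching with the at most $kb^3$ registrations of a vertex appended to its record. This tells $x$ whether the repair is executed. If so, $x$ distributes the changes along the same tree.
\end{proof}

\section{Cutting the Long Cycles}\label{sec:long}
Giving the marked edges a new color destroys all short cycles. We now use the small size of the components of $H$ a second time, to destroy the long cycles with the same color.

\begin{theorem}\label{thm:conversion}
A $k$-orientation of a simple graph can be converted w.h.p.\ into a rooted partition into $k+1$ forests of depth $\O(k^4\log n)$ in $\poly(k,\log n)$ CONGEST rounds.
\end{theorem}
\begin{proof}
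Number the outgoing edges of each vertex, apply Lemma \ref{lem:short}, and give all marked edges color $k+1$. Every component of $H$, including the isolated vertices, independently becomes a \emph{center} with probability $1/2$. Every other component picks one of its vertices $v$ and a color $i\le k$ uniformly at random. If $v$ has an outgoing edge of color $i$ that ends in a center, this edge receives color $k+1$.

After contracting the components of $H$, the newly recolored edges form disjoint stars. Thus color $k+1$ is a forest whose trees have diameter at most $3k+2$, and it can be rooted in $\O(k)$ rounds.

Let $P$ be a directed path with $L$ edges that has a color $i\le k$ before the random step. A component of $H$ has at most $k+1$ vertices. Hence among any $k+1$ consecutive edges of $P$, one joins two different components, and each component is incident with at most $2(k+1)$ edges of $P$. We can therefore greedily select
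\[
\frac{L}{4(k+1)^2}\ge 4(k+1)^2c_0\ln n
\]
edges of $P$ that join pairwise disjoint pairs of components. Each of them is recolored with probability at least $1/(4k(k+1))$, and these events are independent. So $P$ survives with probability at most $n^{-c_0}$. As $P$ is determined by its first edge, there are at most $n^2$ such paths, and w.h.p.\ none survives. Every long cycle contains such a path. Consequently the colors $1,\dots,k$ form rooted forests of depth less than $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:congest}]
We may assume $d\le n$. Let $K=\ceil{(1+\epsilon/2)d}\le3d$. We first compute a $K$-orientation with Dinitz' algorithm \cite{Di}, as in \cite{Ko,GS}. Start from any orientation and give each arc capacity one. A vertex $v$ with $\outdeg(v)>K$ simulates a private source, attached with capacity $\outdeg(v)-K$. A vertex with $\outdeg(v)<K$ simulates a private sink, attached with capacity $K-\outdeg(v)$. Augmenting along a path means reversing its edges.

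Let $R=\O(\epsilon^{-1}\log n)$ be as in Lemma \ref{lem:growth}, with $K$ in place of $k$. For $h=1,\dots,R$, build the layered network of augmenting paths with $h$ edges of $G$ by breadth-first search, and augment by a blocking flow from Theorem \ref{thm:blocking}. By the standard property of Dinitz' algorithm, every augmenting path has more than $h$ edges of $G$ after phase $h$. Suppose that a vertex has outdegree greater than $K$ at the end. Then all vertices reachable from it by at most $R$ edges have outdegree at least $K$, and the sets $X_r$ of vertices reachable by at most $r$ edges contradict Lemma \ref{lem:growth}.

Now split the resulting $K$ pseudoforests into $\ceil{K/k}$ groups of at most $k=\ceil{6/\epsilon}$ each. The groups are edge-disjoint, so Theorem \ref{thm:conversion} can be applied to all of them at the same time. The number of forests is at most
\[
K+\ceil{K/k}\le\ceil{(1+\epsilon/2)d}+\ceil{\epsilon d/2}\le\ceil{(1+\epsilon)d}+1.
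\]
For the last claim, take $d=p$ and $\epsilon=1/p$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}
It is not enough to run a fast algorithm on a dense graph that looks sparse locally. The algorithm will produce a monochromatic cycle, but this error may not be visible in any one neighborhood. We show that some such cycle is covered by a constant number of neighborhoods, and that their union is still a legal input.

Fix integers $\nu$ and $2\le a<k\le\nu^{1/8}$, and put
\[
\lambda=\frac ka,\qquad \Lambda=\frac{\ln\nu}{\ln\lambda},\qquad t=\max\bigl(2a-k,\floor{a/2}\bigr).
\]
In the next three lemmas, we assume that $\Lambda$ exceeds a sufficiently large absolute constant. Since $\Lambda\le k\ln\nu$, this makes $\nu$ large as well. We have
\begin{align}\label{eq:t}
\min(\lambda,2)\le a/t\le\lambda^3.
\end{align}
The first inequality follows from $k(2a-k)\le a^2$. For the second, $t\ge a/3$ and $a-t\le k-a$ give $a/t\le1+3(\lambda-1)$.

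\begin{lemma}\label{lem:base}
There is a simple graph $J$ with at most $a\nu^{1/4}$ vertices, at least $\lambda^5|V(J)|$ edges, and girth $g\ge\Lambda/720$.
\end{lemma}
\begin{proof}
Let $\kappa=\lambda^5$. If $\kappa\ge4/3$, put $D=\ceil{2\kappa}\le\kappa^5$ and $l=1$. Otherwise put $D=3$ and $l=\floor{1/(3(\kappa-1))}$, so that $1/(8\ln\kappa)\le l\le a$. In both cases $l/\ln D\ge1/(9\ln\kappa)$.

Let $g_0=\floor{\ln\nu/(8\ln D)}$, which is at least three. Theorem \ref{thm:es} gives a $D$-regular graph with girth at least $g_0$ and at most $\nu^{1/8}$ vertices. Replace each edge by a path of $l$ edges to obtain $J$. The ratio of edges to vertices is $D/2\ge\kappa$ in the first case and $3l/(3l-1)\ge\kappa$ in the second. Moreover, $|V(J)|\le|E(J)|\le l\nu^{1/4}$, and the girth is at least $lg_0\ge\ln\nu/(144\ln\kappa)=\Lambda/720$.
\end{proof}

For a graph $Q$, let $Q^{(t)}$ arise by replacing each vertex with $t$ copies and each edge with a complete bipartite graph between the copies of its ends. The graph $J^{(t)}$ is simple and has at most $\nu$ vertices.

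\begin{lemma}\label{lem:mono}
Every $k$-coloring of the edges of $J^{(t)}$ has a monochromatic cycle of length at most $3\Lambda$.
\end{lemma}
\begin{proof}
By \eqref{eq:t}, the ratio of edges to vertices in $J^{(t)}$ is at least $t\lambda^5\ge k\lambda$. Hence some monochromatic subgraph has ratio at least $\lambda$. Let $Q$ be such a subgraph with the fewest vertices. By minimality, every $A\subseteq V(Q)$ is incident with at least $\lambda|A|$ edges of $Q$.

Let $B_r$ be the ball of radius $r$ around a fixed vertex of $Q$. The edges incident with $B_r$ lie inside $B_{r+1}$. So if $B_{r+1}$ induces a forest in $Q$, then $|B_{r+1}|>\lambda|B_r|$. For $r=\floor{\Lambda}+1$ we have $\lambda^r>\nu$, and thus $B_r$ does not induce a forest. It contains a cycle of length at most $2r+1\le3\Lambda$.
\end{proof}

Let $\rho=\floor{\Lambda/14400}\le g/20$ and $s=10^5$. A \emph{patch} is a union of at most $s$ balls of radius $2\rho$ in $J$. There are at most $\nu^s$ nonempty patches.

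\begin{lemma}\label{lem:patch}
For every patch $S$, the graph $J[S]^{(t)}$ has arboricity at most $a$.
\end{lemma}
\begin{proof}
A simultaneous breadth-first search from the centers of the balls partitions $S$ into at most $s$ trees of depth at most $2\rho$. A further edge within one tree, or two edges between the same pair of trees, would close a cycle of length at most $8\rho+2<g$. Hence $J[S]$ is a forest with at most $s^2$ additional edges. A vertex set that spans a cycle has at least $g$ elements. Therefore every nonempty $S'\subseteq S$ satisfies
\[
e_J(S')\le\beta(|S'|-1),\qquad\text{where }\beta=1+\frac{s^2}{g-1}.
\]
As $\Lambda$ is large, $\beta\le2$. As $\Lambda\ge\ln\nu/(\lambda-1)$ and $\nu$ is large, also $\beta\le\lambda$. By \eqref{eq:t}, $t\beta\le a$.

Let $A$ be a nonempty set of vertices of $J[S]^{(t)}$ that contains $a_u$ copies of each $u\in S$, and let $S_j=\{u:a_u\ge j\}$. Then $\sum_{j=1}^t|S_j|=|A|$, and the number of edges spanned by $A$ is
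\[
\sum_{uv\in E(J[S])}a_ua_v\le t\sum_{uv\in E(J[S])}\min(a_u,a_v)=t\sum_{j=1}^te_J(S_j)\le t\beta(|A|-1).
\]
The lemma follows from \eqref{eq:nw}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Put $\nu=\floor{n^{1/(s+2)}}$. If $c$ is small enough, then $k\le\nu^{1/8}$ and $\Lambda=\Theta(\log n/\log(k/a))$, and the statement is trivial unless $\Lambda$ is as large as assumed above. It then suffices to show that an algorithm with at most $\rho-1$ rounds fails with probability greater than $1/2$ on some legal input.

Reserve $\nu^{s+1}$ disjoint blocks of $\nu$ identifiers from $\{1,\dots,n\}$. Label $J^{(t)}$ with one block, and run the algorithm on it for $\rho-1$ rounds with parameters $n,a,k$. Give each edge the color output by its smaller end, or color $1$ if that output is not in $\{1,\dots,k\}$. By Lemma \ref{lem:mono}, there is a monochromatic cycle of length at most $3\Lambda$ for every outcome of the random bits. It projects to a closed walk in $J$. Take every $\rho$-th vertex of this walk as the center of a ball. As $\ceil{3\Lambda/\rho}\le s$, this defines a patch $S$, which contains all vertices within distance $\rho$ of the walk.

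With the same identifiers and random bits, the vertices of the cycle cannot distinguish $J^{(t)}$ from $J[S]^{(t)}$. So the algorithm fails on the latter graph. By averaging, there is a fixed patch $S$ for which it fails on $J[S]^{(t)}$ with probability at least $\nu^{-s}$.

Choose such a labeled graph for each block, take their disjoint union, and pad it with isolated vertices to $n$ vertices. The result is simple and has arboricity at most $a$ by Lemma \ref{lem:patch}. The parts use independent random bits. Hence the algorithm succeeds with probability at most $(1-\nu^{-s})^{\nu^{s+1}}\le e^{-\nu}<1/2$.
\end{proof}

\section{Conclusion and Outlook}
For $2\le a<k\le n^c$, partitioning graphs of arboricity at most $a$ into $k$ forests takes $\Theta(\log n/\log(k/a))$ LOCAL rounds, up to an additive constant. Randomization does not help, and neither lists nor parallel edges make the problem harder. For $k=a+1$, the complexity is $\Theta(a\log n)$.

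Our CONGEST algorithm is weaker. It needs a second extra forest, randomization and a simple graph, and its round complexity is a polynomial of high degree that we have not tried to optimize. One extra forest pays for short augmenting paths and the other holds the surplus graph. We do not know whether a single forest can serve both purposes when messages are small.

\appendix
\section{Table With Round Complexities}\label{sec:table}
\begin{table}[h]
\centering\small
\caption{Selected distributed algorithms for forest partitions. They are randomized LOCAL algorithms unless noted otherwise.\label{tab:rounds}}
\begin{tabular}{llll}
\toprule
Forests or list size & Rounds & Note & Reference\\
\midrule
$(2+\epsilon)\Gamma$ & $\O(\epsilon^{-1}\log n)$ & deterministic, CONGEST & \cite{BE10}\\
$(1+\epsilon)\Gamma$ & $\poly(\epsilon^{-1},\log n)$ & simple, $\epsilon\Gamma=\Omega(\sqrt{\Gamma\log n})$ & \cite{GS}\\
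$\Gamma+3$ & $\O(\Delta^2\Gamma\log^4n\log\Delta)$ & & \cite{HSV}\\
$(1+\epsilon)\Gamma$ & $\O(\epsilon^{-1}\log^4n\log\Delta)$ & $\epsilon\Gamma=\Omega(\log\Delta/\log\log\Delta)$ & \cite{HSV}\\
$(1+\epsilon)\Gamma$ & $\O(\epsilon^{-1}\log^3n)$ & simple, $\epsilon\Gamma=\Omega(\sqrt{\log\Delta}+\log\Gamma)$ & \cite{HSV}\\
$(1+\epsilon)\Gamma$ & $\O(\epsilon^{-1}\log^4n)$ & lists, $\epsilon\Gamma=\Omega(\log n)$ & \cite{HSV}\\
\midrule
$\ceil{(1+\epsilon)\Gamma}$ & $\O(\epsilon^{-1}\log n)$ & deterministic, lists & this paper\\
$\Gamma+1$ & $\O(\Gamma\log n)$ & deterministic, lists & this paper\\
$\Gamma+2$ & $\poly(\Gamma,\log n)$ & simple, CONGEST & this paper\\
\bottomrule
\end{tabular}
\end{table}

\end{document}
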